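# Degrees, conductors, and eigenvalues of irreducible characters

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Hung–Tiep conjecture: the field of values of an irreducible character $\chi$ of a finite group has index at most $\chi(1)$ in the smallest cyclotomic field containing it. The proof combines the classification of finite simple groups with an elementary theorem on eigenvalues, obtained by the counting argument of Klyachko and Mkrtchyan. The same theorem gives, without the classification, Feit's conjecture for all characters whose conductor has at most six prime divisors.

## 0. Introduction

The *conductor* $c(\chi)$ of a character $\chi$ is the least $c$ such that the field of values $\mathbb Q(\chi)$ lies in the $c$-th cyclotomic field $\mathbb Q_c$. The following old result ties this number to the structure of the group.

**Brauer Theorem** [Bra64]. *If the conductor $c$ of an irreducible character of a finite group $G$ is divisible by the square of each of its prime divisors, then $G$ has an element of order $c$.*

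Brauer's argument goes back to Blichfeldt and Burnside. It also works when $\mathbb Q(\chi)$ is a cyclic extension of $\mathbb Q$, but it fails for a field such as $\mathbb Q(\sqrt{5\cdot13},\sqrt{13\cdot17})$. Feit [Fei80] asked whether the conclusion holds for every irreducible character. This is true for solvable groups [AC86], [FT86], and there is a reduction to a condition on simple groups [BKNT]. A stronger form of the conjecture requires an eigenvalue of order $c$ in the representation; see [BKNT], [BN25], and, for related questions, [Her26].

Our main aim is a companion conjecture, which compares the conductor with the degree.

**Hung–Tiep Conjecture** [HT]. *Every irreducible character $\chi$ of a finite group satisfies*
$$[\mathbb Q_{c(\chi)}:\mathbb Q(\chi)]\le\chi(1).$$

For solvable groups, the left-hand side even divides the right-hand side [Cra88]; the three-dimensional characters of $A_5$ show that this divisibility fails in general. The inequality is also known in special cases, such as degree at most three [HT] and prime degree (Hung, Tiep, and Zalesski). It would follow from the strong form of Feit's conjecture.

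In Section 3, we show that

> *the Hung–Tiep conjecture is true for all finite groups.*

The principal tool is the Main Theorem, stated in Section 1 and proved in Section 4. It comes from the method of [KM17], where a set of homomorphisms is cut, by means of their "tails", into classes whose size is the order of a given subgroup. We cut the group itself into such classes and sum character values over them.

We do not prove Feit's conjecture in full, but Section 2 gives the following classification-free results:

> *Feit's conjecture, in its strong form, holds whenever $c(\chi)$ has at most six prime divisors; and in all cases the group has an element whose order divides $c(\chi)$ and is at least $c(\chi)^{4/5}$.*

The classification of finite simple groups is used only in Lemma 4.

**Notation.** Characters are complex characters of finite groups. An *eigenvalue of $\chi$* is an eigenvalue of some matrix of a representation affording $\chi$. Taking powers of matrices shows that the set of orders of eigenvalues is closed under taking divisors. We write $\mu$ for the group of all roots of unity, $\mu_n$ for its subgroup of order $n$, and $\mathbb Q^{ab}$ for $\mathbb Q(\mu)$. The $p$-part of an integer $n$ is $n_p$, and $n_\pi=\prod_{p\in\pi}n_p$. The $\ell$-part and $\ell'$-part of a group element $g$ are $g_\ell$ and $g_{\ell'}$. The symbols $\mathrm{PSL}^\pm$ and $E_6^\pm$ cover both the untwisted and the twisted groups.

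## 1. Main Theorem

**Main Theorem.** *Let $\chi$ be an irreducible character and let $E$ be a subfield of $\mathbb Q(\chi)$ such that at most one Sylow subgroup of $\mathrm{Gal}(E/\mathbb Q)$ is non-cyclic. Then $E\subseteq\mathbb Q(\zeta)$ for some eigenvalue $\zeta$ of $\chi$.*

To apply this, put $c=c(\chi)$ and $A=\mathrm{Gal}(\mathbb Q(\chi)/\mathbb Q)$, and fix a set $\pi$ of prime divisors of $c$. For $p\in\pi$, the group $\mathrm{Gal}(\mathbb Q_c/\mathbb Q_{c/p})$ is cyclic of order $p$ or $p-1$. Its image in $A$ is nontrivial by the minimality of $c$. Choose a subgroup $J_p$ of prime order in this image and put
$$\pi_\ell=\{p\in\pi\;:\;|J_p|=\ell\}.$$
Each $p\in\pi_\ell$ either equals $\ell$ or is congruent to $1$ modulo $\ell$. We call a prime $\ell$ *obstructive* if every homomorphism $A\to\mathbb C^*$ is trivial on some $J_p$ with $p\in\pi_\ell$.

**Lemma 0.**

1) *For any prime $\ell$ and any homomorphism $\xi\colon A\to\mathbb C^*$, the character $\chi$ has an eigenvalue of order $\prod c_p$, where $p$ ranges over the primes from $\pi$ such that $p\in\pi_\ell$ or $\xi(J_p)\ne1$.*

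2) *If $\ell$ is obstructive, then $|\pi_\ell|\ge\ell+1$, and the product of the subgroups $J_p$, $p\in\pi_\ell$, is neither cyclic nor direct.*

3) *If at most one prime is obstructive, then $\chi$ has an eigenvalue of order $c_\pi$.*

**Proof.** 1) Let $E$ be the fixed field of the $\ell'$-part of $\ker\xi$. Its Galois group is the product of an $\ell$-group and a cyclic $\ell'$-group. Hence $E\subseteq\mathbb Q_m$, where $m$ is the order of an eigenvalue. For the indicated $p$, the group $J_p$ acts nontrivially on $E$, so $E\not\subseteq\mathbb Q_{c/p}$. Since $E\subseteq\mathbb Q_{\gcd(m,c)}$, we obtain $c_p\mid m$.

2) The homomorphisms trivial on $J_p$ form a subgroup of index $\ell$, and $\ell$ such subgroups cannot cover a finite group. If the product of the $J_p$ is cyclic or direct, then it has a linear character nontrivial on each $J_p$, and this character extends to $A$.

3) Choose $\ell$ such that no other prime is obstructive. For each prime $r\ne\ell$ dividing $|A|$, take a homomorphism of $r$-power order that is nontrivial on all $J_p$ with $p\in\pi_r$. Apply 1) to the product of these homomorphisms. ∎

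## 2. Applications. Orders of elements

In this section, $\pi$ is the set of all prime divisors of $c=c(\chi)$.

**Theorem on Six Primes.** *An irreducible character $\chi$ of $G$ has an eigenvalue of order $c(\chi)$ (and so $G$ has an element of this order) in each of the following cases:*

a) *$c(\chi)$ has at most six prime divisors;*

b) *at most one Sylow subgroup of $\mathrm{Gal}(\mathbb Q(\chi)/\mathbb Q)$ is non-cyclic.*

**Proof.** By Lemma 0(2), two obstructive primes would require at least $3+4$ prime divisors of $c$ and two non-cyclic Sylow subgroups of $A$. Thus Lemma 0(3) applies. ∎

In general, only a small proportion of the primes can be lost.

**Theorem on Four Fifths.** *Let $\chi$ be an irreducible character, and assign a weight $u_p\ge0$ to each $p\in\pi$. Then $\chi$ has an eigenvalue of order $c_\rho$ for some subset $\rho\subseteq\pi$ carrying at least $4/5$ of the total weight.*

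The weights $u_p=\log c_p$ give the assertion from the introduction.

**Proof.** For each prime $r$, put $x_r=\frac1r\sum_{p\in\pi_r}u_p$. Choose $\ell$ with the largest $x_\ell$. A uniformly random homomorphism $\xi\colon A\to\mathbb C^*$ is trivial on $J_p$ with probability $1/|J_p|$. Hence, for some $\xi$, the primes omitted in Lemma 0(1) have total weight at most $\sum_{r\ne\ell}x_r$.

The total weight of $\pi$ is $\sum_r rx_r$, so it suffices to verify that
$$\sum_{r\ne\ell}(5-r)x_r\le\ell x_\ell .$$
The left-hand side is at most $2x_3$ if $\ell=2$, at most $3x_2$ if $\ell=3$, and at most $3x_2+2x_3$ if $\ell\ge5$. In each case the inequality follows from the maximality of $x_\ell$. ∎

## 3. Applications. Degrees

**Theorem on Degrees and Conductors.** *Every irreducible character $\chi$ satisfies $[\mathbb Q_{c(\chi)}:\mathbb Q(\chi)]\le\chi(1)$.*

The reduction to quasisimple groups uses standard Clifford theory. The difficulty is that extending a representation from a normal subgroup can create new irrationalities, so we first introduce a way to measure them.

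Let $N\subset\mathrm{GL}(W)$ be a finite irreducible group and let $K$ be the field generated by its traces. For a field $E\supseteq K$, let $E[N]$ be the $E$-span of $N$ in $\mathrm{End}\,W$. The group $N$ spans $\mathrm{End}\,W$ over $\mathbb C$, and the trace form is nondegenerate. Therefore $K[N]$ is a central simple $K$-algebra of dimension $(\dim W)^2$, and
$$x\in E[N]\iff \mathrm{tr}(nx)\in E\ \text{ for all } n\in N.$$

The normaliser of $N$ in $\mathrm{GL}(W)$ is finite modulo scalars. Its elements of finite order are therefore those with determinant in $\mu$. They form a group $\widehat N$, and each element of the normaliser is proportional to an element of $\widehat N$.

By the Skolem–Noether theorem, each $x\in\widehat N$ lies in $t_xK[N]$ for a scalar $t_x$, unique modulo $K^*$. We can take for $t_x$ any nonzero trace on the coset $Nx$, so $t_x\in\mathbb Q^{ab}$. The map $x\mapsto t_xK^*$ is a homomorphism trivial on $N$. In particular, some power of $t_x$ lies in $K$.

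We call a positive integer $m$ *admissible* for $N$ if $K\subseteq\mathbb Q_m$ and $t_x\in\mu\mathbb Q_m$ for all $x\in\widehat N$. We call $N$ *economical* if $[\mathbb Q_m:K]\le\dim W$ for some admissible $m$.

**Proof of the theorem.** It suffices to embed $\mathbb Q(\chi)$ in some cyclotomic field with index at most $\chi(1)$. We use induction on $\chi(1)$, the case $\chi(1)=1$ being clear.

Suppose that $\chi=\psi^G$, where $\psi$ is a character of a proper subgroup $H$. Then $\mathbb Q(\chi)\subseteq\mathbb Q(\psi)$, and the conjugates of $\psi$ over $\mathbb Q(\chi)$ are distinct constituents of $\chi|_H$. Thus $[\mathbb Q(\psi):\mathbb Q(\chi)]\le\chi(1)/\psi(1)$, and the induction hypothesis finishes this case.

So we can assume that $G\subset\mathrm{GL}(V)$ is primitive and $\dim V>1$. Then normal subgroups act homogeneously, and abelian normal subgroups are scalar. We claim that $G$ has a nonabelian normal subgroup $N$ that is economical on its irreducible submodule $W$.

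*Suppose that $G$ has no components.* Then the Fitting subgroup contains its centraliser, so $R=O_r(G)$ is nonabelian for some prime $r$. Let $N/Z(R)$ be a minimal normal subgroup of $G/Z(R)$ contained in $R/Z(R)$. Then $N$ is an $r$-group of class two, and it is economical by Lemma 1 below.

*Suppose that $G$ has a component $L$.* Let $N$ be its normal closure. The group $G$ permutes the components of $N$ transitively and preserves the character of $W$. Hence we can identify $N$ with $L\otimes\dots\otimes L$ acting on $W=W_1\otimes\dots\otimes W_1$, where $W_1$ is a faithful irreducible $L$-module. The groups $N$ and $L$ have the same trace field.

The group $\widehat N$ is generated by $\widehat L\otimes\dots\otimes\widehat L$ and the transpositions of tensor factors. These transpositions lie in $\mathbb Q[N]$, since the transposition on $W_1\otimes W_1$ equals
$$\frac{\dim W_1}{|L|}\sum_{g\in L}g\otimes g^{-1}.$$
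So every number admissible for $L$ is admissible for $N$, and $N$ is economical by Lemma 4 below. This proves the claim.

Now take an admissible $m$ with $[\mathbb Q_m:K]\le\dim W$, and write $V=W\otimes U$. The finite group $Y=\widehat N\cap\mathbb Q_m[N]$ satisfies $\mu Y=\widehat N$. Consequently, the finite group
$$\widetilde G=\{(g,y)\in G\times Y\;:\; g\text{ and }y\text{ induce the same automorphism of }N\}$$
projects onto $G$. For $(g,y)\in\widetilde G$, we have $g=y\otimes u$, and $(g,y)\mapsto u$ is an irreducible representation of $\widetilde G$ on $U$. Its character $\psi$ satisfies
$$\chi(ng)=\mathrm{tr}(ny)\,\psi(g,y)\qquad\text{for all }n\in N.$$
The traces $\mathrm{tr}(ny)$ lie in $\mathbb Q_m$ and are not all zero. Hence $\mathbb Q_m(\chi)=\mathbb Q_m(\psi)$.

By induction, $[\mathbb Q_k:\mathbb Q(\psi)]\le\dim U$ for $k=c(\psi)$. Since $K\subseteq\mathbb Q(\chi)$, we obtain
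$$[\mathbb Q_m\mathbb Q_k:\mathbb Q(\chi)]=[\mathbb Q_m\mathbb Q_k:\mathbb Q_m(\psi)]\cdot[\mathbb Q_m(\chi):\mathbb Q(\chi)]\le\dim U\cdot\dim W=\chi(1).$$
It remains to prove Lemmas 1 and 4.

**Lemma 1.** *An irreducible $r$-group $N\subset\mathrm{GL}(W)$ of class two is economical.*

**Proof.** The traces vanish outside the centre $Z$, so $K=\mathbb Q_{|Z|}$ and a transversal of $Z$ in $N$ is a basis of $\mathrm{End}\,W$. Put $m=4$ if $|Z|=2$, and $m=|Z|$ otherwise. Then $[\mathbb Q_m:K]\le2\le\dim W$. The field $\mathbb Q_m$ contains an algebraic integer $\gamma$ with $\gamma\bar\gamma=r$, namely $1+i$ or a quadratic Gauss sum.

Let $x\in\widehat N$. Changing $x$ within $Nx$, we can assume that $t_x=\mathrm{tr}\,x\ne0$. The number $t_x\bar t_x$ is the trace of conjugation by $x$ on $\mathrm{End}\,W$. It is the sum of the values of the linear character $nZ\mapsto[n,x]$ over the subgroup of $x$-fixed elements of $N/Z$. Being nonzero, it equals $r^j$ for some $j$.

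Choose $k\ge1$ with $t_x^k\in K$. There is only one prime ideal over $r$ in $\mathbb Q_m$, so $(t_x/\gamma^j)^k$ is a unit. All its conjugates have absolute value one. By Kronecker's theorem, $t_x/\gamma^j\in\mu$. Thus $m$ is admissible. ∎

In the next two lemmas, $N\subset\mathrm{GL}(W)$ is an arbitrary finite irreducible group, and $w$ is the (even) number of roots of unity in $K$.

**Lemma 2.** *There is a finite group $X$ with $N\subseteq X\subseteq\widehat N$, $\ \mu X=\widehat N$, and $X\cap\mu=\mu_w$, such that, for all $x\in X$,*
$$t_x^w\in K,\qquad\text{and}\qquad t_x\in\mu K\ \Longrightarrow\ t_x\in K.$$

**Proof.** Each $\sigma\in\mathrm{Gal}(\mathbb Q^{ab}/K)$ gives a homomorphism
$$\nu_\sigma\colon\widehat N\to\mu,\qquad x\mapsto\sigma(t_x)/t_x,$$
which is trivial on $N$. For each prime $r$, choose $\sigma_r\in\mathrm{Gal}(\mathbb Q^{ab}/K)$ moving a root of unity of order $rw_r$. Let $\nu(x)$ be the product over all $r$ of the $r$-parts of $\nu_{\sigma_r}(x)$. Only the primes dividing the order of $x$ contribute.

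On scalars, $\nu$ is a surjection $\mu\to\mu$ with kernel $\mu_w$. So $X=\ker\nu$ is finite and satisfies $\mu X=\widehat N$ and $X\cap\mu=\mu_w$.

Since $\sigma$ and $\sigma_r$ commute,
$$\sigma_r(\nu_\sigma(x))\,\nu_{\sigma_r}(x)=\sigma(\nu_{\sigma_r}(x))\,\nu_\sigma(x).$$
For $x\in X$, this shows that $\sigma_r$ fixes the $r$-part of $\nu_\sigma(x)$. Hence $\nu_\sigma(x)\in\mu_w$ for all $\sigma$, that is, $t_x^w\in K$.

Finally, if $x\in X$ and $t_x\in\varepsilon K$ with $\varepsilon\in\mu$, then $\nu(\varepsilon)=\nu(x)=1$, so $\varepsilon\in K$. ∎

Fix such a group $X$. Let $\varphi$ be its (irreducible) character on $W$, and put
$$F=\mathbb Q(\varphi)=K(t_x:x\in X),\qquad c=c(\varphi),\qquad \pi=\{p\;:\;p\mid c,\ c_p\nmid w\}.$$
The number $c$ is admissible. The map $\sigma\mapsto\nu_\sigma$ gives an embedding
$$\mathrm{Gal}(F/K)\hookrightarrow\mathrm{Hom}(X/N\mu_w,\ \mu_w),\qquad\text{where } X/N\mu_w\hookrightarrow\mathrm{Out}\,N. \tag{1}$$

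**Lemma 3.** *If $\varphi$ has an eigenvalue of order $c_\pi$, then $N$ is economical.*

**Proof.** Let $\zeta$ be such an eigenvalue of $x\in X$. Since $x^w\in K[N]$, the characteristic polynomial of $x^w$ has coefficients in $K$. Therefore $[K(\zeta^w):K]\le\dim W$.

Put $c'=\mathrm{lcm}(c,2)$, and let $e$ be the least common multiple of $w$ and the order of $\zeta^w$. Then $e\mid c'$, and each prime divisor of $c'/e$ divides $w$. Moreover, if $8\mid c'$, then $4\mid e$: either $4\mid w$, or $w_2=2$ and $2\in\pi$. It follows that $\mathbb Q_{c'}/\mathbb Q_e$ is cyclic of degree $c'/e$, and its intermediate fields are precisely the $\mathbb Q_m$ with $e\mid m\mid c'$. In particular, $K(\zeta^w)=\mathbb Q_m$ for such an $m$.

For any $y\in X$, the field $\mathbb Q_m(t_y)\subseteq\mathbb Q_{c'}$ is a Kummer extension of $\mathbb Q_m$ of some degree $n$ dividing $w$. So it equals $\mathbb Q_{mn}=\mathbb Q_m(\varepsilon)$, where $\varepsilon$ is a root of unity of order $mn$. By Kummer theory, $t_y\in\varepsilon^i\mathbb Q_m$ for some $i$. Thus $m$ is admissible. ∎

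For the last lemma, we need some known data on simple groups. Let $S$ be a nonabelian finite simple group, let $o$ be the largest order of an element of $\mathrm{Aut}\,S$, and **assume that $o>5\cdot10^4$**. This excludes the sporadic groups, the Tits group, and the groups with exceptional Schur multipliers. In the list below, a "character" is a nontrivial irreducible character of the Schur cover of $S$.

**(a)** The Sylow subgroups of $\mathrm{Out}\,S$ for odd primes are cyclic, unless $S$ is $\mathrm P\Omega_8^+(q)$, $E_6^\pm(q)$, or $\mathrm{PSL}_k^\pm(q)$ with $k$ not a power of two. For $\mathrm{PSL}^\pm_k(q)$, they become cyclic modulo the diagonal automorphisms [GLS98].

**(b)** If $S$ is alternating, the character fields are composita of quadratic fields. If $S=\mathrm{PSL}_2(q)$, each character field is at most quadratic or has the form $\mathbb Q(\varepsilon+\varepsilon^{-1})$ with $\varepsilon\in\mu$. This is seen from the classical character tables of Frobenius and Schur.

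**(c)** If $S$ is classical of rank $n\ge2$, then $o\le q^{n+1}/(q-1)\le2q^n$ [GMPS15]. In particular, $q^n>25000$. In this range, the formulae for the smallest degrees in [TZ96] give the following rounded bounds.

| $S$ | characters excepted | lower bound for the other degrees |
|---|---|---|
| $\mathrm{PSL}_3^\pm(q)$, $n=2$ | Weil characters | $q^3/4$ |
| $\mathrm{PSL}_4^\pm(q)$, $n=3$ | Weil characters | $q^4/3$ |
| $\mathrm{PSL}_{n+1}^\pm(q)$, $n\ge4$ | Weil characters | $q^{2n-2}/2$ |
| $\mathrm{PSp}_{2n}(q)$, $n\ge2$ | Weil characters ($q$ odd) | $q^{2n-1}/4$ |
| $\Omega_{2n+1}(q)$, $n\ge3$, $q$ odd | at most one | $q^{2n-1}/4$ |
| $\mathrm P\Omega_{2n}^\pm(q)$, $n\ge4$ | at most one | $q^{2n-2}/4$ |

**(d)** The Weil characters of symplectic groups have at most quadratic fields. Those of $\mathrm{SL}_k^\pm(q)$, $k\ge3$, are indexed, bijectively and compatibly with the Galois action, by the linear characters $\lambda$ of a cyclic group of order $q\mp1$. The character indexed by $\lambda$ extends to a character of $\mathrm{GL}_k^\pm(q)$ with values in $\mathbb Q(\lambda)$ [TZ96], [TZ97].

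**(e)** If $S$ is exceptional, put $Q=q^n$, where $n=1,1,2,2,4,4,6,7,8$ for ${}^2B_2$, ${}^2G_2$, $G_2$, ${}^2F_4$, ${}^3D_4$, $F_4$, $E_6^\pm$, $E_7$, $E_8$, respectively. (For the Suzuki and Ree groups, $q$ is the odd power of $2$ or $3$.) The element orders of $S$ are at most $3Q$; see [KS09] for odd $q$, and the descriptions of element orders surveyed in [GMSVY23] for even $q$. Also $|\mathrm{Out}\,S|\le\log_2Q$. Hence $o\le3Q\log_2Q$ and $Q>1500$. By [Lüb01], all characters of $E_6^\pm(q)$ have degree at least $q^9(q^2-1)$, and each of the other groups has at most two characters of degree less than $Q^2/2$.

**Lemma 4.** *An irreducible quasisimple group $N\subset\mathrm{GL}(W)$ is economical.*

**Proof.** Assume the contrary. Put $S=N/Z(N)$ and $d=\dim W$, let $\theta$ be the character of $N$ on $W$, and let $o$ be the largest element order in $\mathrm{Aut}\,S$. Note that $X/\mu_w$ embeds in $\mathrm{Aut}\,S$.

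We apply Section 1 to $\varphi$ and $\pi$. By Lemmas 3 and 0(3), at least two primes are obstructive. Let $\ell$ be an odd one. We draw three conclusions.

*The group is large.* Choose $\xi$ nontrivial on two distinct subgroups $J_p$ belonging to another obstructive prime. Lemma 0(1) gives an element of $X$ with an eigenvalue whose order is divisible by $c_p$ for these two primes $p$ and for all $p\in\pi_\ell$. Since $c_p\nmid w$, each of these primes divides the order of this element modulo $\mu_w$. The set $\pi_\ell$ contains at least $\ell+1$ primes, each equal to $\ell$ or congruent to $1$ modulo $\ell$. Therefore
$$o\ge(3\cdot7\cdot13\cdot19)\cdot(2\cdot5)>5\cdot10^4,$$
and (a)–(e) apply.

*The field is large.* The subgroups $J_p$, $p\in\pi$, fix $\mathbb Q_w$. So the Sylow $\ell$-subgroup of $\mathrm{Gal}(F/\mathbb Q_w)$ is non-cyclic by Lemma 0(2). Together with (1), this gives
$$K\ne\mathbb Q;\qquad \ell\text{ divides }[K:\mathbb Q_w]\text{ if the Sylow $\ell$-subgroups of }\mathrm{Out}\,S\text{ are cyclic}. \tag{2}$$

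*The degree is small.* Apply the Theorem on Four Fifths to $\varphi$, giving each prime $p\mid c$ the weight $\log[\mathbb Q_w\mathbb Q_{c_p}:\mathbb Q_w]$. We obtain an eigenvalue $\zeta$ with
$$[\mathbb Q_w(\zeta):\mathbb Q_w]\ge[\mathbb Q_c:\mathbb Q_w]^{4/5}.$$
The left-hand side is at most $o$, because $\zeta^k\in\mu_w$ for some positive $k\le o$. Since $c$ is admissible and $N$ is not economical, $d<[\mathbb Q_c:K]$. Hence
$$d\cdot[K:\mathbb Q_w]<o^{5/4}. \tag{3}$$

Now we go through the possibilities for $S$.

*Alternating groups.* These contradict (2), by (a) and (b).

*The groups $\mathrm{PSL}_2(q)$.* By (2), (a), and (b), we have $K=\mathbb Q(\varepsilon+\varepsilon^{-1})$, where $\varepsilon$ has some order $k$. Then $w=2$, and $\mathrm{Gal}(F/K)$ is a $2$-group by (1). So restriction to $K$ identifies the Sylow $\ell$-subgroup of $\mathrm{Gal}(F/\mathbb Q)$ with that of
$$\mathrm{Gal}(\mathbb Q_k/\mathbb Q)=\prod_p(\mathbb Z/k_p\mathbb Z)^*.$$
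For $p\in\pi_\ell$, the subgroup $J_p$ goes into the factor indexed by $p$. Thus the product of these subgroups is direct, contrary to Lemma 0(2).

*Weil characters.* For symplectic groups, these contradict (2), by (a) and (d).

For $\mathrm{PSL}_k^\pm(q)$ with $k\ge3$, fact (d) gives $K=\mathbb Q(\lambda)=\mathbb Q_w$. It also shows that $t_x\in\mu K$ whenever $x\in X$ induces an inner-diagonal automorphism. By Lemma 2, such $t_x$ lie in $K$. So the image of (1) consists of homomorphisms trivial on the diagonal automorphisms. By (a), the Sylow $\ell$-subgroup of $\mathrm{Gal}(F/K)=\mathrm{Gal}(F/\mathbb Q_w)$ is cyclic, a contradiction.

*Other characters of classical groups.* A character that is alone below the bound in (c) is rational, so it differs from $\theta$ by (2). If $S\ne\mathrm{PSL}_4^\pm(q)$, the table and the inequality $q^{n/4}>12$ give
$$d\ge q^{3n/2}/4>3q^{5n/4}>(2q^n)^{5/4}\ge o^{5/4}.$$
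If $S=\mathrm{PSL}_4^\pm(q)$, then $q^4/(q-1)>5\cdot10^4$, so $q>36$. By (a) and (2),
$$d\cdot[K:\mathbb Q_w]\ge3d\ge q^4>(2q^3)^{5/4}\ge o^{5/4}.$$
Both inequalities contradict (3).

*Exceptional groups other than $E_6^\pm(q)$.* By (a) and (2), we have $[K:\mathbb Q_w]\ge3$. So $\theta$ has at least three Galois conjugates, and $d\ge Q^2/2$ by (e). For $Q>1500$,
$$3d\ge\tfrac32Q^2>(3Q\log_2Q)^{5/4}\ge o^{5/4},$$
contrary to (3).

*The groups $E_6^\pm(q)$.* Here $q^6>1500$, so $q\ge4$ and
$$d\ge q^9(q^2-1)>(18q^6\log_2q)^{5/4}\ge o^{5/4}.$$
This last contradiction with (3) proves Lemma 4, and with it the Theorem on Degrees and Conductors. ∎

## 4. Proof of the main theorem

We borrow the notions of tail, core, and similarity from [KM17]. In the language of that paper, we regard $g\in G$ as the homomorphism $\mathbb Z^2\to G$ sending a generator of degree one to $g_\ell$ and a generator of degree zero to $g_{\ell'}$. Attaching character values to counts of this kind goes back to Frobenius and Isaacs [Isa70]. The integrality we need could also be extracted from Brauer's induction theorem; the argument below gives it directly.

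Choose a prime $\ell$ such that $\mathrm{Gal}(E/\mathbb Q)$ is the product of an $\ell$-group and a cyclic $\ell'$-group. Let $P$ be a Sylow $\ell$-subgroup of $G$ (possibly trivial).

The *tail* of $g\in G$ is the pair consisting of $g_{\ell'}$ and the sequence of cosets $(g^iP)_{i\in\mathbb Z}$. Conjugation by $P$ induces an action on tails. Two elements are *similar* if their tails lie in one orbit. The stabiliser of the tail of $g$ is the *core*
$$D_g=C_G(g_{\ell'})\cap\bigcap_{i\in\mathbb Z}g^iPg^{-i}.$$
It is normalised by $g$, and the group
$$M_g=\langle g\rangle D_g=\langle g_{\ell'}\rangle\times\langle g_\ell\rangle D_g$$
is nilpotent.

For $m\ge1$, add up, with multiplicities, those irreducible constituents of $\chi|_{M_g}$ whose conductor is $m$. Let $\chi_m(g)$ be the value of this sum at $g$. Then $\chi=\sum_m\chi_m$, and $\chi_m$ takes values in $\mathbb Q_m$. The function $\chi_m$ is invariant under conjugation by $P$, though perhaps not by $G$. For a character $\beta$ of $G$, put
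$$a_m(\beta)=\frac1{|P|}\sum_{g\in G}\chi_m(g)\,\beta(g^{-1}).$$

**Proposition.**

1) *The elements having the same tail as $g$ form the coset $gD_g$. Hence the similarity class of $g$ is a disjoint union of $|P:D_g|$ conjugates of this coset under $P$.*

2) *The number $a_m(\beta)$ is a rational integer, and $a_m(\beta^\tau)=a_m(\beta)$ for all $\tau\in\mathrm{Gal}(\mathbb Q^{ab}/\mathbb Q_m)$.*

**Proof.** 1) If $h\in D_g$, then $(gh)_{\ell'}=g_{\ell'}$ and $(gh)^i\in g^iD_g\subseteq g^iP$. So $gh$ has the same tail as $g$.

Conversely, suppose that $g'$ has the same tail as $g$, and put $h=g^{-1}g'$. Then $h$ centralises $g_{\ell'}$, and
$$hg^iP=g^{-1}(g')^{i+1}P=g^iP\qquad\text{for all }i.$$
Thus $h\in D_g$.

2) All elements of $gD_g$ have the same core $D=D_g$ and the same group $M=M_g$. On this coset, therefore, the summand in $a_m(\beta)$ agrees with the character of an $M$-module $T$. Since $D$ is normal in $M$, the sum over $gD$ equals $|D|$ times the trace of $g$ on the fixed subspace $T^D$. By 1), the sum over the whole similarity class is $|P|$ times this trace. So $a_m(\beta)$ is an algebraic integer.

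If $k$ is coprime to $|G|$, then $M_{g^k}=M_g$. Hence the automorphism of $\mathbb Q_{|G|}$ raising the $|G|$-th roots of unity to the power $k$ sends the summand at $g$ to the summand at $g^k$. This shows that $a_m(\beta)$ is rational. Finally, $\tau$ fixes all values of $\chi_m$, so
$$a_m(\beta)=\tau(a_m(\beta))=a_m(\beta^\tau).\qquad∎$$

Now put $A=\mathrm{Gal}(\mathbb Q(\chi)/\mathbb Q)$. Let $\xi\colon A\to\mathbb C^*$ be the projection onto the cyclic $\ell'$-part of $\mathrm{Gal}(E/\mathbb Q)$, followed by an embedding of that part in $\mathbb C^*$. Consider the algebraic integers
$$b_m=\sum_{\sigma\in A}\xi(\sigma)\,a_m(\chi^\sigma).$$
The characters $\chi^\sigma$ are irreducible and distinct, so
$$\sum_mb_m=|G:P|\sum_{\sigma\in A}\xi(\sigma)\langle\chi,\chi^\sigma\rangle=|G:P|.$$
Consequently, some $b_m$ is not divisible by $\ell$. Fix such an $m$, and let $A_m$ be the image of $\mathrm{Gal}(\mathbb Q^{ab}/\mathbb Q_m)$ in $A$.

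By the Proposition, the function $\sigma\mapsto a_m(\chi^\sigma)$ is integer-valued and constant on the cosets of $A_m$. So $b_m$ is a multiple of $\sum_{\tau\in A_m}\xi(\tau)$. This sum equals $|A_m|$ if $\xi$ is trivial on $A_m$, and zero otherwise. It follows that $A_m$ is an $\ell'$-subgroup of $\ker\xi$. Such a subgroup acts trivially on $E$, and therefore $E\subseteq\mathbb Q_m$.

Since $b_m\ne0$, the restriction of $\chi$ to some nilpotent subgroup $M_g$ has an irreducible constituent $\psi$ of conductor $m$. Irreducible characters of nilpotent groups are monomial, so $\psi$ is induced from a linear character $\lambda$ of a subgroup $H$. By Frobenius reciprocity, $\lambda$ is a constituent of $\chi|_H$. A generator $\zeta$ of the cyclic group $\lambda(H)$ is therefore an eigenvalue of $\chi$. As $\mathbb Q(\psi)\subseteq\mathbb Q(\zeta)$, we obtain $E\subseteq\mathbb Q_m\subseteq\mathbb Q(\zeta)$. The Main Theorem is proved. ∎
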